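\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newtheorem*{maincor}{Corollary~\ref{cor:unprovable}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\atr}{\mathbf{ATR}_0}
\newcommand{\zc}{\mathbf{ZC}}
\newcommand{\zfc}{\mathbf{ZFC}}
\newcommand{\N}{\mathbb N}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\nxt}{\operatorname{next}}

\title{Borel colourings of trees and iterated power sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Marks, there are $d$-regular acyclic Borel graphs without a Borel $d$-colouring. The proof relies on Borel determinacy, and it has been open whether there is a proof in second order arithmetic. We show that for $d\geq 3$ there is not even a proof in Zermelo set theory. Over arithmetical transfinite recursion, the theorem is equivalent to the existence of countable transitive models in which the power set operation is iterated along any given countable well order. To prove this, we extend the hereditary binary representation of numbers along well orders and realize it on the edges of a forest.
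\end{abstract}

\maketitle

\section{Introduction}

Some theorems about Borel sets of reals can only be proved with the help of much larger sets. The best known case is Borel determinacy. D.~Martin's proof~\cite{martin75} iterates the power set operation through all countable ordinals, and H.~Friedman~\cite{friedman71} has shown that this cannot be avoided. In the present paper we find the same phenomenon in a basic theorem about the colouring of trees.

A Borel $d$-colouring of a Borel graph is a partition of its vertices into $d$ independent Borel sets. A.~Kechris, S.~Solecki and S.~Todor\v{c}evi\'c~\cite{KST} have shown that $d+1$ colours suffice when all degrees are at most~$d$. For finite graphs and $d\geq 3$, Brooks' theorem saves one colour unless there is a clique on $d+1$ vertices. A.~Marks~\cite{marks} discovered that the Borel version of this result fails even in the absence of cycles: For each~$d\geq 3$ there is a $d$-regular acyclic Borel graph with no Borel $d$-colouring. We refer to this statement as Marks' theorem.

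Marks derived his theorem from Borel determinacy, and his method has become a central tool of descriptive combinatorics (see e.\,g.~\cite{CJMST,homomorphism}). The usual alternatives are not available, since Brooks' theorem does hold for measurable and for Baire measurable colourings~\cite{CMT}. The question whether determinacy is needed goes back to~\cite{marks}. In particular, one would like to know whether Marks' theorem can be proved in second order arithmetic. H.~Towsner and L.~Westrick~\cite{towsner-westrick} have shown that results of this kind fail in the $\omega$-model of hyperarithmetical sets, for a suitable reading of ``Borel''. As far as we know, it had not been ruled out that Marks' theorem is provable in the theory~$\atr$ of arithmetical transfinite recursion, which is the usual base theory for Borel sets in reverse mathematics (see~\cite{simpson09}).

We will determine the precise strength of Marks' theorem. Our approach resembles an idea of J.~Aguilera, A.~Freund, M.~Rathjen and A.~Weiermann~\cite{AFRW}. They consider a Goodstein process, which runs in $\omega$ steps and only involves a finite order $b(i)$ at step~$i$, and allow it to change its coefficients along embeddings $c_i:b(i)\to b(i+1)$. The process then reflects a construction over the direct limit of these embeddings, which can be any countable well order. In this way the binary representation and the Ackermann function extend into the transfinite, and termination becomes equivalent to a set existence principle. We consider a process that marks edges of a forest, with the tower function at the place of the Ackermann function. No theorem from~\cite{AFRW} will be needed.

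Let us describe the finite construction from which we start. By a \emph{cubic forest} we mean a $3$-regular acyclic Borel graph. An \emph{edge selection} is a Borel injection that sends each vertex to an incident edge. Up to presentation, this is an antimatching in the sense of~\cite{marks} or a sinkless orientation in the sense of~\cite{sinkless}. Suppose that some edges of a cubic forest are marked with numbers below~$b$. Deleting the marked edges leaves components that we call cells, and we assume that each cell touches an edge with mark~$n$ for every~$n<b$. Since the vertices are reals, each edge has a lower and an upper end. A number $r<2^b$ now directs the marked edges: Those with mark~$n$ point upwards if $2^n$ occurs in the binary representation of~$r$, and downwards otherwise. If each cell has an outgoing edge, then it is easy to obtain an edge selection. A cell without an outgoing edge determines all digits of~$r$. Hence each cell rules out at most one value of~$r$.

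This observation survives when we replace $b$ by~$\N$. Each component of the forest then rules out only countably many reals~$r$. Cantor's diagonal argument provides a real that is not ruled out. However, this real depends on an enumeration of the component, while we need all vertices of the component to agree on it. Friedman~\cite{friedman81} has proved that no Borel diagonalization is independent of the enumeration, and that this fact is unprovable in second order arithmetic. To go further, we make the binary representation hereditary, so that the exponents are read off from the forest as well. Representations of finite height correspond to the finite levels $V_n$ of the cumulative hierarchy. If new heights may be inserted between the old ones while the edges are being marked, then we reach $V_\lambda$ for any countable ordinal~$\lambda$. The matching notion of diagonalization is the following (see Section~\ref{sect:hierarchy} for the coding).

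\begin{definition}\label{def:diagonalizer}
Let $\lambda$ be a countable limit ordinal. A \emph{$\lambda$-diagonalizer} is a Borel map that transforms each code for a countable transitive set $C\subseteq V_\lambda$ into a code for a set $F(C)$ with
\begin{equation*}
F(C)\subseteq C\quad\text{and}\quad F(C)\in V_\lambda\setminus C,
\end{equation*}
where the set $F(C)$ depends on $C$ but not on its code.
\end{definition}

We can now state our main result, which is numbered according to the place where it is proved. By $\zc$ we denote Zermelo set theory with the axiom of choice.

\begin{mainthm}
The following are equivalent over~$\atr$:
\begin{enumerate}[label=(\roman*)]
\item Marks' theorem: for every $d\geq 3$ there is a $d$-regular acyclic Borel graph with no Borel $d$-colouring,
\item for some $d\geq 3$ there is an acyclic Borel graph with degrees at most~$d$ that has no Borel $d$-colouring,
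\item some cubic forest has no edge selection,
\item no countable limit ordinal $\lambda$ admits a $\lambda$-diagonalizer,
\item for any $P\subseteq\N$ and any well order $X$ on~$\N$, there is a countable transitive model of $\zc$ that contains $P$ and $X$ and satisfies ``$X$ is isomorphic to an ordinal~$\alpha$ such that $V_{\omega+\alpha}$ exists''.
\end{enumerate}
\end{mainthm}

Together with G\"odel's theorem, this answers the question from above:

\begin{maincor}
For no $d\geq 3$ is the instance of Marks' theorem provable in second order arithmetic, in $\zfc$ without the power set axiom, or in~$\zc$. This remains true if $\zc$ is extended by the statement that a fixed computable well order is isomorphic to an ordinal~$\alpha$ such that $V_{\omega+\alpha}$ exists.
\end{maincor}

Thus Marks' theorem needs uncountably many iterations of the power set operation, in the same sense as Borel determinacy. One cannot hope for an equivalence with Borel determinacy itself. Indeed, (v) is a true $\Pi^1_2$-statement and hence holds in every $\beta$-model, while Borel determinacy fails in the minimal $\beta$-model of second order arithmetic~\cite{friedman71}.

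Let us say which parts of the argument are new. The implication from~(v) to~(i) is due to Marks and Martin, and we recall its proof in Appendix~\ref{appendix:game}. The implication from~(iv) to~(v) is a variant of Friedman's results on Borel diagonalization for equivalence relations~\cite{friedman81}. We give a direct proof in Section~\ref{sect:models}, because we need the additional condition $F(C)\subseteq C$. Our main contribution is the implication from~(iii) to~(iv), which occupies Sections~\ref{sect:markings} and~\ref{sect:hierarchy}. The step from~(ii) to~(iii) in Section~\ref{sect:colourings} is elementary and similar in spirit to reductions in~\cite{marks}.

\section{From finite orders to markings of forests}\label{sect:markings}

In this section we show that the pairs from any countable linear order can be placed on the edges of a cubic forest, in such a way that each cell touches all of them.

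We begin with our conventions in~$\atr$. A map on Cantor or Baire space is called Borel if its values are computed, from the argument and a fixed parameter, by an arithmetical recursion along a fixed well order. This matches the usual definition in terms of Borel codes (cf.~\cite[Section~V.3]{simpson09}). All our graphs have bounded degree and come with Borel maps that list the neighbours of each vertex, which is no restriction by the Lusin--Novikov theorem. Hence a vertex~$x$ provides an enumeration of its component, and anything that is defined by an arithmetical recursion over this enumeration is Borel in~$x$. Finite sets of vertices are treated as points, and choices between finitely many points are made according to the lexicographic order. This order also distinguishes the \emph{lower} and the \emph{upper} end of an edge. The following comes from~\cite[Section~4]{KST}.

\begin{lemma}[$\atr$]\label{lem:mis}
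Any Borel graph has a maximal independent set that is Borel. If all degrees are at most~$\Delta$, then there is a Borel $(\Delta+1)$-colouring.
\end{lemma}
\begin{proof}
Enumerate the basic open sets as $U_0,U_1,\dots$. In step~$n$, add all vertices in~$U_n$ that have no neighbour in $U_n$ and no neighbour that was added before. The result is independent. It is maximal because each vertex lies in some $U_n$ that avoids its finitely many neighbours. Removing a maximal independent set lowers the degree of each remaining vertex, so that the second claim follows by iteration.
\end{proof}

\begin{definition}[$\atr$]\label{def:marking}
Consider a cubic forest $G$ and a countable linear order~$X$. An \emph{$X$-marking} of $G$ is a Borel map that assigns to some edges, called \emph{marks}, a \emph{type} $(\eta,\xi)$ with $\eta<_X\xi$. The components that remain when all marks are deleted are called \emph{cells}. We require that each cell contains, for every type, an end of some mark with this type.
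\end{definition}

Markings will be built from sparse sets at rapidly increasing scales, which is a familiar technique (see e.\,g.~\cite{GJS}). Distances to an edge are measured to the nearer end, and the distance between different components is infinite.

\begin{lemma}[$\atr$]\label{lem:sparse}
Let $r\geq 1$, and let $N$ be a set of edges in an acyclic graph, any two of which have distance greater than~$8r$. Then each path with $6r$ vertices contains $r$ consecutive vertices that have distance greater than $r$ from~$N$.
\end{lemma}
\begin{proof}
Two edges within distance $r$ of the path have distance less than~$8r$. So at most one edge $e\in N$ is this close. Any two vertices within distance $r$ of $e$ have distance at most $2r+1$. As the graph is acyclic, those on our path lie among $2r+2$ consecutive vertices. The other vertices of the path form at most two intervals, and there are at least $4r-2\geq 2r$ of them.
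\end{proof}

\begin{proposition}[$\atr$]\label{prop:marking}
Any cubic forest $G$ has an $X$-marking, for any countably infinite linear order~$X$.
\end{proposition}
\begin{proof}
Write $X$ as the direct limit of finite orders $b(i)$ with embeddings $c_i:b(i)\to b(i+1)$. We first treat the pairs from~$b(0)$. When we pass from $b(i)$ to $b(i+1)$, the existing marks stay in place while their types are changed along~$c_i$, and we treat the new pairs one by one. In the limit, each type from $X$ is treated at exactly one step~$k\in\N$. So it suffices to construct disjoint Borel sets $M_0,M_1,\dots$ of edges such that each component of $G_\infty:=G-\bigcup_kM_k$ contains an end of an edge from each~$M_k$.

Put $r_k=2\cdot 100^k$ and $G_k=G-\bigcup_{i<k}M_i$. Call a vertex \emph{$k$-free} if, for each $i<k$, its distance from $M_i$ in the graph $G_i$ is greater than~$r_i$. Among the edges of $G_k$ with two $k$-free ends, we use Lemma~\ref{lem:mis} to pick a maximal set $M_k$ in which any two edges have $G_k$-distance greater than~$8r_k$. By construction, the sets $M_k$ are disjoint, and no vertex lies on two edges from their union. Hence all degrees in $G_\infty$ are at least two, so that each vertex starts arbitrarily long paths in~$G_\infty$.

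We first show that any path in $G_k$ with $r_k$ vertices contains two consecutive $k$-free vertices. For $k=0$ this is trivial. A path in $G_{k+1}\subseteq G_k$ with $r_{k+1}\geq 6r_k$ vertices contains $r_k$ consecutive vertices with $G_k$-distance greater than $r_k$ from~$M_k$, by Lemma~\ref{lem:sparse}. To these we apply the induction hypothesis. Since $M_k$ is maximal, we can conclude that
\begin{equation}\label{eq:dense}\tag{$*$}
\text{each vertex has $G_k$-distance at most $9r_k$ from $M_k$.}
\end{equation}

Now fix $k$ and put $N=\bigcup_{j>k}M_j$. We claim that distinct edges from $N$ have $G_{k+1}$-distance greater than~$r_{k+1}$. Otherwise, take a counterexample $e\in M_i$ and $e'\in M_j$ with $k<i\leq j$ for which this distance is minimal. By minimality, the connecting path contains no edge from~$N$. It thus lies in $G_\infty\subseteq G_i$. But the $G_i$-distance between $e$ and $e'$ exceeds $r_i\geq r_{k+1}$, by the choice of $M_i$ if $i=j$, and since the ends of $e'$ are $j$-free if $i<j$.

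Finally, consider a component $K$ of~$G_\infty$. In view of $r_{k+1}\geq 8\cdot 9r_k$, we can apply Lemma~\ref{lem:sparse} in $G_{k+1}$ to a long path in~$K$. This yields an $x\in K$ with $G_{k+1}$-distance greater than $9r_k$ from~$N$. Take a shortest path in $G_k$ from $x$ to an end of an edge in~$M_k$. It uses no edge from $M_k$ and hence lies in~$G_{k+1}$. By~(\ref{eq:dense}) it has length at most~$9r_k$, so that it uses no edge from $N$ either. Hence it stays in~$K$.
\end{proof}

Note that the construction is indifferent to the embeddings~$c_i$. The assumption that their direct limit is well founded will only enter in the next section, where we evaluate a marking by recursion.

\section{Markings and the cumulative hierarchy}\label{sect:hierarchy}

In this section we use a marking to attach sets to the vertices of a cubic forest. We then show that a diagonalizer gives rise to an edge selection. Let us first record how partial selections are completed. In the following lemma we allow multigraphs, where loops and pairs of parallel edges count as cycles.

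\begin{lemma}[$\atr$]\label{lem:complete}
A Borel multigraph $G$ has an edge selection in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item There is a Borel set $O$ of edges with a Borel choice of one direction for each of them, such that every component of $G-O$ contains the tail of an edge from~$O$.
\item Every component of $G$ contains a cycle.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Each tail selects one of its outgoing edges. Any other vertex selects the first edge on a shortest path in $G-O$ that leads to a tail. An edge in $O$ can only be selected by its tail. Any other edge can only be selected by an end that is further from the set of tails than the other end, in the graph~$G-O$.

(b) Use Lemma~\ref{lem:mis} to pick a maximal family of vertex-disjoint cycles, treating the cycles in order of length. Direct each of them cyclically, and let $O$ be the set of their edges. Every component of $G$ contains one of these cycles, and a shortest path to their union avoids~$O$. Hence~(a) applies.
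\end{proof}

We now fix our coding of sets (cf.~\cite[Section~VII.3]{simpson09}). Countable ordinals are given by well orders. A code for a countable transitive $C\subseteq V_\lambda$ consists of a set $D\subseteq\N$, a binary relation on $D$ and a map $D\to\lambda$ that ranks this relation, such that $C$ is the image of the transitive collapse. A subset of $C$ is coded by its preimage in~$D$. Equality, membership and the rank $\rk(a)$ of coded sets are computed by arithmetical recursion along~$\lambda$, and are thus Borel in the code.

\begin{definition}[$\atr$]\label{def:labels}
Consider a cubic forest with a $\lambda$-marking, for a countable limit ordinal~$\lambda$. A mark of type $(\eta,\xi)$ is said to have \emph{level}~$\xi$. By recursion on $\xi<\lambda$, we define a \emph{label} $\ell_\xi(x)$ for each vertex~$x$:
\begin{enumerate}[label=(\roman*)]
\item A mark $\{x,y\}$ of type $(\eta,\xi)$ is \emph{active} if we have $\ell_\eta(x)=\ell_\eta(y)$. In this case, the common label is called its \emph{value}.
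\item The \emph{$\xi$-regions} are the components that remain when we delete the active marks of level $\xi$ and all marks of level above~$\xi$.
\item The label $\ell_\xi(x)$ is the set of values of those active marks of level $\xi$ that have their upper end in the $\xi$-region of~$x$.
\end{enumerate}
We say that a $\xi$-region \emph{sees} a set $a$ if it contains an end of some active mark with level $\xi$ and value~$a$.
\end{definition}

By induction, $\ell_\xi(x)$ is a countable subset of~$V_\xi$. It only depends on the $\xi$-region of~$x$. Each $\xi$-region is a union of cells, and for $\xi<\zeta$ each $\zeta$-region is a union of $\xi$-regions. The labels in one component form a countable transitive set. A code for this set can be computed from any vertex of the component, by arithmetical recursion along~$\lambda$. For finite~$\xi$, one may identify a set $a$ with the number $\sum_{b\in a}2^b$ (recursively). Then the values of marks are exponents in a hereditary binary representation, as in the introduction.

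The next result is the core of the paper. Informally, it shows that a region can take care of itself if it fails to see a set whose elements are seen everywhere.

\begin{theorem}[$\atr$]\label{thm:selection}
If there is a $\lambda$-diagonalizer for some countable limit ordinal~$\lambda$, then every cubic forest has an edge selection.
\end{theorem}
\begin{proof}
Let $F$ be the diagonalizer. Given a cubic forest~$G$, we use Proposition~\ref{prop:marking} to pick a $\lambda$-marking. We will define a set $O$ as in Lemma~\ref{lem:complete}(a), separately on each component $\Gamma$ of~$G$.

Call a set $a\in V_\lambda$ \emph{ubiquitous} if it is seen by every $\zeta$-region in~$\Gamma$, for every $\zeta$ with $\rk(a)<\zeta<\lambda$. As $\lambda$ is a limit, any ubiquitous set is a label. Let $C$ be the largest transitive set that consists of ubiquitous sets, and put
\begin{equation*}
r:=F(C)\quad\text{and}\quad\xi:=\rk(r).
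\end{equation*}
Since we have $r\subseteq C$, the set $C\cup\{r\}$ is transitive. In view of $r\notin C$, it follows that $r$ is not ubiquitous. Let $\zeta>\xi$ be minimal such that some $\zeta$-region in $\Gamma$ does not see~$r$. The $\zeta$-regions in $\Gamma$ that do not see $r$ will be called \emph{blind}. We put the following edges into~$O$:
\begin{enumerate}[label=(\arabic*)]
\item Each active mark of level $\xi$ with an end in a blind region. It is directed from the lower to the upper end if its value lies in~$r$, and from the upper to the lower end otherwise.
\item Each mark of type $(\xi,\zeta)$ with an end $x$ that lies in a blind region and satisfies $\ell_\xi(x)=r$. It is directed away from~$x$.
\end{enumerate}
A mark as in~(2) cannot be active, since it would then have value~$r$, which the blind region does not see. So its other end $y$ satisfies $\ell_\xi(y)\neq r$, and the direction is unambiguous. We also learn that no edge from $O$ is deleted when the $\zeta$-regions are formed. Hence both ends of such an edge lie in the same blind region. On the other hand, all edges from $O$ are deleted when the $\xi$-regions are formed. Thus each $\xi$-region is connected in~$G-O$.

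Let $K$ be a $\xi$-region inside a blind region, and write $\ell$ for the value of $\ell_\xi$ on~$K$. We show that $K$ contains a tail, by distinguishing three cases.

First assume $\ell=r$. As $K$ contains a cell, it contains an end of a mark with type~$(\xi,\zeta)$. This end is a tail by~(2).

Next, assume that there is an $a\in\ell\setminus r$. By definition of~$\ell$, some active mark with level $\xi$ and value $a$ has its upper end in~$K$. This end is a tail by~(1).

In the remaining case there is an $a\in r\setminus\ell$. We have $a\in C$ and $\rk(a)<\xi$, so that $K$ sees~$a$. Consider a mark that witnesses this. Its upper end is not in~$K$, due to $a\notin\ell$. So $K$ contains its lower end, which is a tail by~(1).

It follows that each vertex in a blind region is connected to a tail in~$G-O$. From any other vertex of~$\Gamma$, a shortest path to the union of the blind regions avoids~$O$. Hence every component of $G-O$ contains a tail.

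It remains to note that $O$ and its directions are Borel. From any vertex of $\Gamma$ we can compute codes for the labels and for~$C$. An application of $F$ yields a code for~$r$. From this we find $\xi$ and~$\zeta$, and we can decide conditions~(1) and~(2). The outcome does not depend on the vertex from which we have started, because $F(C)$ is independent of the code for~$C$. Now Lemma~\ref{lem:complete}(a) yields an edge selection.
\end{proof}

\section{From missing models to diagonalizers}\label{sect:models}

In this section we construct a diagonalizer from a failure of statement~(v) in Theorem~\ref{thm:main}. As in Friedman's work~\cite{friedman81}, the point is that a canonical attempt to build a model will never stop producing new sets. We organize this attempt as in Zermelo's proof of the well ordering theorem~\cite{zermelo}.

Fix a set $P\subseteq\omega$ and a countable limit ordinal $\delta>\omega$. Any transitive set $S$ will be considered as a structure with the relation $\in$ and with predicates for $S\cap P$ and for the sets $S\cap V_\xi$, where $\xi<\delta$. If $S$ comes with an order, then the latter is also part of the structure. Definability refers to first order formulas with parameters.

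\begin{definition}[$\atr$]
A \emph{stage} is a countable transitive set $S\subseteq V_\delta$ (possibly empty) with a linear order~$<$, such that each non-empty definable subset has a least element. It is \emph{closed} if all definable subsets of $S\cap V_\xi$ are elements of~$S$, for every $\xi<\delta$.
\end{definition}

\begin{lemma}[$\atr$]\label{lem:closed}
If $(S,<)$ is a closed stage, then $S$ is a model of $\zc$ with $P\in S$. If a well order $X\in S$ on $\N$ has type $\alpha$ with $\omega+\alpha<\delta$, then $S$ satisfies ``$X$ is isomorphic to $\alpha$ and $V_{\omega+\alpha}$ exists''.
\end{lemma}
\begin{proof}
Extensionality and foundation hold since $S$ is transitive. The sets that are demanded by pairing, union, power set and separation are definable, and their ranks lie below the limit~$\delta$. The same holds for the choice functions that pick least elements with respect to~$<$. By induction, each $\xi<\delta$ lies in~$S$, as it is the set of ordinals in $S\cap V_\xi$. In particular we get $\omega\in S$ and then $P\in S$. Another induction shows that $S$ contains the sequence $\langle S\cap V_\eta\rangle_{\eta<\xi}$ for each $\xi<\delta$. In the limit step, note that the shorter sequences are the only ones that satisfy the recursive clauses for the cumulative hierarchy in~$S$, so that their union is definable. In the same way, $S$ contains all initial parts of the isomorphism between $X$ and~$\alpha$, including the isomorphism itself.
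\end{proof}

Fix an enumeration of all pairs $(\varphi,\xi)$ of a formula $\varphi(z,p_1,\dots,p_n)$ and an ordinal $\xi<\delta$. If the stage $(S,<)$ is not closed, then there is a first pair such that
\begin{equation*}
\{z\in S\cap V_\xi\,|\,(S,<)\vDash\varphi(z,p_1,\dots,p_n)\}\notin S
\end{equation*}
holds for some parameters. For this pair, the displayed condition is a definable property of the parameters. We can thus minimize $p_1,\dots,p_n$ one after the other. The resulting set will be denoted by $\nxt(S,<)$. It is a subset of $S$ and lies in $V_\delta\setminus S$.

\begin{proposition}[$\atr$]\label{prop:diagonalizer}
If no stage is closed, then there is a $(\delta+\omega)$-diagonalizer.
\end{proposition}
\begin{proof}
Consider a countable transitive $C\subseteq V_{\delta+\omega}$. For a set $N$ that is linearly ordered by inclusion, we write $\mathcal S(N)$ for the set $\bigcup N$ with the relation
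\begin{equation*}
a<a'\quad:\Leftrightarrow\quad\text{some member of $N$ contains $a$ but not $a'$}.
\end{equation*}
Given $B\in N$, we put $N_B=\{B'\in N\,|\,B'\subsetneq B\}$. Let us call $N$ a \emph{tower} if we have $N\in C$ and the following holds:
\begin{enumerate}[label=(T\arabic*)]
\item The set $N$ is linearly ordered by inclusion, and each non-empty subset of $N$ that is definable over $C$ has a least element.
\item For each $B\in N$, the structure $\mathcal S(N_B)$ is a stage, and we have
\begin{equation*}
B=\textstyle\bigcup N_B\cup\{\nxt(\mathcal S(N_B))\}.
\end{equation*}
\end{enumerate}

We first show that $\mathcal S(N)$ is a stage when $N$ is a tower. By~(T1), each $a\in\bigcup N$ lies in a least $B\in N$. By~(T2) this entails $a=\nxt(\mathcal S(N_B))$. Hence $\bigcup N$ is a transitive subset of~$V_\delta$, and $B\mapsto\nxt(\mathcal S(N_B))$ is an order isomorphism between $N$ and~$\mathcal S(N)$. Any set that is definable over $\mathcal S(N)$ is definable over~$C$, with $N$ as an additional parameter. If it is non-empty, then the first member of $N$ that meets it provides its least element.

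Next, we show that of any two towers $N$ and~$N'$, one is an initial segment of the other. The set
\begin{equation*}
I=\{B\in N\cap N'\,|\,N_B=N'_B\}
\end{equation*}
is a common initial segment and definable over~$C$. If it was different from both towers, we would have least elements $B\in N\setminus I$ and $B'\in N'\setminus I$. These satisfy $N_B=I=N'_{B'}$. Now~(T2) would yield $B=B'$ and hence $B\in I$.

Let $N^*$ be the union of all towers. Each tower is an initial segment of~$N^*$, and we have $N^*\subseteq C$ since $C$ is transitive. If $N^*\notin C$, then we put $F(C)=N^*$. Otherwise $N^*$ is itself a tower, because (T1) and~(T2) are inherited from the initial segments that cover it. In this case $\mathcal S(N^*)$ is a stage, which is not closed by assumption. So we can form
\begin{equation*}
a=\nxt(\mathcal S(N^*)),\qquad B=\textstyle\bigcup N^*\cup\{a\},\qquad N^+=N^*\cup\{B\}.
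\end{equation*}
We have $N^+\notin C$. For otherwise $N^+$ would be a tower, which would entail $B\in N^*$ and thus $a\in\bigcup N^*$. Let $F(C)$ be the first of the three sets $a,B,N^+$ that does not lie in~$C$. We get $F(C)\subseteq C$, since $a\subseteq C$ holds in any case, while $a\in C$ implies $B\subseteq C$, and $B\in C$ implies $N^+\subseteq C$.

In all cases, $F(C)$ has rank at most~$\delta+1$. Its definition does not mention a code for~$C$. Given such a code, the satisfaction relations for $C$ and for the countably many structures $\mathcal S(N)$ and $\mathcal S(N_B)$ with $B\in N\in C$ are obtained by arithmetical recursion along~$\N$. A code for $F(C)$ is arithmetical in these relations. Hence $F$ is Borel.
\end{proof}

\section{From edge selections to colourings}\label{sect:colourings}

In this section we show that Marks' theorem fails if all cubic forests have edge selections. We then deduce the results from the introduction. The selections will be applied to auxiliary graphs, by means of the following lemma. We only need it for one fixed number~$\Delta$.

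\begin{lemma}[$\atr$]\label{lem:transversal}
Assume that every cubic forest has an edge selection.
\begin{enumerate}[label=(\alph*)]
\item Given a Borel family of disjoint triples and a Borel family of disjoint pairs, there is a Borel set that consists of one point from each triple and includes none of the pairs.
\item Given a Borel graph with degrees at most $\Delta$ and a Borel family of disjoint sets with $3^{2\Delta}$ vertices each, there is an independent Borel set that meets all sets in the family.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Discard the pairs that are not covered by the triples. Form a multigraph with the triples as vertices. Each pair yields an edge between the triples that contain its points, and each point of a triple that is in no pair yields a loop. The components without a cycle form a cubic forest. The others are covered by Lemma~\ref{lem:complete}(b). So we have an edge selection. From each triple, pick one of its points that belongs to the selected edge. As no edge is selected twice, we never pick both points of a pair.

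(b) By Lemma~\ref{lem:mis} for the line graph, the edges can be split into $2\Delta$ Borel matchings. For each matching in turn, divide the current sets into triples and keep the points that are provided by~(a). Each round divides the size of the sets by three and removes an end of every edge in the matching. At the end, one point of each set is left.
\end{proof}

\begin{proposition}[$\atr$]\label{prop:colouring}
Assume that every cubic forest has an edge selection. For $d\geq 3$, any acyclic Borel graph $G$ with degrees at most $d$ has a Borel $d$-colouring.
\end{proposition}
\begin{proof}
By removing $d-3$ maximal independent sets, we reduce to the case of $d=3$. Pick a further maximal independent Borel set~$I$, and let $J$ be the subgraph that is induced on its complement. All degrees in $J$ are at most two. So each component of $J$ is a finite path, a ray or a \emph{line}, i.\,e.~a path that is infinite in both directions. A vertex with degree at most one in $J$ will be called an \emph{endpoint}. Each vertex $v$ on a line has a unique neighbour $w(v)\in I$. Our aim is to modify $I$ so that all lines are cut.

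Define a Borel graph $H$ on the vertices of the lines, in which $v\neq v'$ are adjacent if
\begin{enumerate}[label=(\arabic*)]
\item the vertices $w(v)$ and $w(v')$ have distance at most three in~$G$, or
\item some component of $J$ has endpoints $u$ and $u'$ (possibly equal) that are adjacent to $w(v)$ and $w(v')$, respectively.
\end{enumerate}
Since a component of $J$ has at most two endpoints, the degrees in $H$ are bounded by an absolute constant~$\Delta$. By Lemma~\ref{lem:mis}, there is a maximal Borel family of disjoint subpaths of lines with $3^{2\Delta}$ vertices each. Lemma~\ref{lem:transversal}(b) thus yields a Borel set $A$ that is independent in $H$ and meets every line. Put $W=\{w(v)\,|\,v\in A\}$. Let $U$ consist of the vertices of $J$ that have only one neighbour in~$I$, where this neighbour lies in~$W$. We have $A\subseteq U$. Now consider
\begin{equation*}
I'=(I\setminus W)\cup U.
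\end{equation*}
There are no edges between $U$ and $I\setminus W$. Two adjacent vertices in $U$ would have distinct neighbours in~$W$, since $G$ has no triangles. These neighbours would have distance at most three, which is excluded by~(1). Hence $I'$ is independent.

Let $J'$ be the subgraph on the complement $(J\setminus U)\cup W$ of~$I'$. We claim that no component of $J'$ contains two vertices from~$W$. Otherwise, two such vertices are joined by a path whose inner vertices lie in $J\setminus U$. There is at least one inner vertex, as $W\subseteq I$ is independent. The first and last inner vertices are adjacent to $W$ but do not lie in~$U$. So they have at least two neighbours in~$I$, which makes them endpoints of the same component of~$J$. This is excluded by~(2).

If a component of $J'$ meets~$W$, then we take its unique vertex from $W$ as the root. Any other component is a connected part of $J$ that avoids~$A$. It is thus a finite path or a ray, and we take the least of its one or two extreme vertices as the root. As $G$ is acyclic, the parity of the distance to the root is a Borel $2$-colouring of~$J'$. We use the third colour for~$I'$.
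\end{proof}

All ingredients of the main result are now in place.

\begin{theorem}\label{thm:main}
Statements \textup{(i)} to \textup{(v)} from the introduction are equivalent over~$\atr$.
\end{theorem}
\begin{proof}
Clearly (i) implies~(ii). The implications from (ii) to (iii) and from (iii) to (iv) are the contrapositives of Proposition~\ref{prop:colouring} and Theorem~\ref{thm:selection}, respectively. To derive (v) from~(iv), we may assume that $P$ codes the well order~$X$, say of type~$\alpha$. Put $\delta=\omega+\alpha+\omega$. By~(iv) and Proposition~\ref{prop:diagonalizer}, there is a closed stage. According to Lemma~\ref{lem:closed}, this is a model as required. Finally, (v) implies (i) by Proposition~\ref{prop:game} in the appendix.
\end{proof}

As usual, the theories in the following result are assumed to be consistent.

\begin{corollary}\label{cor:unprovable}
For no $d\geq 3$ is the instance of Marks' theorem provable in second order arithmetic, in $\zfc$ without the power set axiom, or in~$\zc$. This remains true if $\zc$ is extended by the statement that a fixed computable well order is isomorphic to an ordinal~$\alpha$ such that $V_{\omega+\alpha}$ exists.
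\end{corollary}
\begin{proof}
Each of these theories contains~$\atr$. If it proved an instance of Marks' theorem, then it would prove~(ii) and hence~(v). For $\zc$ and its indicated extensions, (v) directly provides a model of the theory in question. The first two theories are interpretable in~$\zc$. In each case, the theory would thus prove its own consistency.
\end{proof}

\begin{remark}
The corollary extends to all strengthenings of Marks' theorem, such as the version for hyperfinite graphs in~\cite{CJMST}. It also applies to another result from~\cite{marks}: There are countable Borel equivalence relations $E$ and $E'$ with infinite classes such that no Borel set meets all $E$-classes while its complement meets all $E'$-classes. To see that this implies~(iii) in each of the theories above, pick a maximal Borel family of disjoint triples within $E$-classes and one of disjoint pairs within $E'$-classes (see~\cite[Lemma~7.3]{kechris-miller}). If (iii) failed, then Lemma~\ref{lem:transversal}(a) would yield a Borel set of the forbidden kind.
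\end{remark}

\appendix

\section{Marks' games in a transitive model}\label{appendix:game}

The purpose of this appendix is to confirm that the argument from~\cite{marks} only needs the models from statement~(v). We use the local form of Martin's theorem~\cite{martin75}: The theory $\zc$ proves that all $\boldsymbol\Sigma^0_\alpha$-games on $\N$ are determined, provided that $\alpha$ is a countable ordinal for which $V_{\omega+\alpha}$ exists. Sharper bounds, also due to Martin, are discussed in~\cite{hachtman}. The instances of replacement that are assumed there hold among the sets of hereditary cardinality at most $|V_{\omega+\alpha}|$, which $\zc$ can represent by well founded relations.

\begin{proposition}[$\atr$]\label{prop:game}
Statement~\textup{(v)} of Theorem~\ref{thm:main} implies Marks' theorem.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the group that is freely generated by involutions $\gamma_0,\dots,\gamma_{d-1}$. Write $Z$ for the space of all $x:\Lambda\to\N$ with $x(g)\neq x(g\gamma_i)$ for all $g$ and~$i$. The group acts on $Z$ by $(\gamma x)(g)=x(\gamma^{-1}g)$, and no generator has a fixed point. Form a multigraph by joining $x$ and $\gamma_ix$ with an edge of index~$i$. The free orbits make up a $d$-regular acyclic Borel graph. Towards a contradiction, assume that it has a Borel colouring $c$ with values below~$d$. Every other orbit contains a cycle, so that Lemma~\ref{lem:complete}(b) provides an edge selection on these orbits. We extend $c$ to $Z$ by taking the index of the selected edge. Then we never have
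\begin{equation}\label{eq:conflict}\tag{$\dagger$}
c(x)=i=c(\gamma_ix).
\end{equation}

For $n\leq d$ and $i<d$, the game $(n,i)$ builds an $x\in Z$ with $x(1)=n$. In round $k\geq 1$, Player~I chooses the values on the reduced words of length $k$ that begin with~$\gamma_i$. Then Player~II chooses the values on the other reduced words of length~$k$. Player~II wins if we have $c(x)=i$. Pick a well order $X$ of type $\alpha$ and a set $P$ that provides $\boldsymbol\Sigma^0_\alpha$-codes for these games, as well as a code for $c$ with ranks in~$X$. In a model as in~(v), all our games are determined. The model evaluates $c$ correctly on its own elements, since recursions along a well order have unique solutions. The plays below are computable from the strategies and hence lie in the model.

For fixed~$n$, Player~I cannot win all games $(n,i)$. Otherwise, we could let the $d$ winning strategies fill their respective parts of $\Lambda$ round by round, to get an $x$ with $c(x)\neq i$ for all $i<d$. By the pigeonhole principle, Player~II thus wins games $(n,i)$ and $(m,i)$ with $n\neq m$. We play against both winning strategies at once. Our first move is $m$ in the first game and $n$ in the second. In round $k+1$ of either game, we give the word $\gamma_ig$ the value that Player~II has given to $g$ in round $k$ of the other game. The outcomes have the form $x$ and $\gamma_ix$. As Player~II wins both, we obtain~(\ref{eq:conflict}).
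\end{proof}

\begin{thebibliography}{99}

\bibitem{AFRW}
J.~P. Aguilera, A.~Freund, M.~Rathjen and A.~Weiermann, \emph{Ackermann and Goodstein go functorial}, Pacific J. Math. \textbf{313} (2021), 251--291.

\bibitem{homomorphism}
S.~Brandt, Y.-J. Chang, J.~Greb\'ik, C.~Grunau, V.~Rozho\v{n} and Z.~Vidny\'anszky, \emph{On homomorphism graphs}, Forum Math. Pi \textbf{12} (2024), e10.

\bibitem{sinkless}
S.~Brandt, O.~Fischer, J.~Hirvonen, B.~Keller, T.~Lempi\"ainen, J.~Rybicki, J.~Suomela and J.~Uitto, \emph{A lower bound for the distributed Lov\'asz local lemma}, Proceedings of STOC 2016, pp.~479--488.

\bibitem{CJMST}
C.~Conley, S.~Jackson, A.~Marks, B.~Seward and R.~Tucker-Drob, \emph{Hyperfiniteness and Borel combinatorics}, J. Eur. Math. Soc. \textbf{22} (2020), 877--892.

\bibitem{CMT}
C.~Conley, A.~Marks and R.~Tucker-Drob, \emph{Brooks' theorem for measurable colorings}, Forum Math. Sigma \textbf{4} (2016), e16.

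\bibitem{friedman71}
H.~Friedman, \emph{Higher set theory and mathematical practice}, Ann. Math. Logic \textbf{2} (1971), 325--357.

\bibitem{friedman81}
H.~Friedman, \emph{On the necessary use of abstract set theory}, Adv. Math. \textbf{41} (1981), 209--280.

\bibitem{GJS}
S.~Gao, S.~Jackson and B.~Seward, \emph{Group colorings and Bernoulli subflows}, Mem. Amer. Math. Soc. \textbf{241} (2016).

\bibitem{hachtman}
S.~Hachtman, \emph{Calibrating determinacy strength in levels of the Borel hierarchy}, J. Symb. Log. \textbf{82} (2017), 510--548.

\bibitem{kechris-miller}
A.~Kechris and B.~Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Mathematics, vol.~1852, Springer, 2004.

\bibitem{KST}
A.~Kechris, S.~Solecki and S.~Todor\v{c}evi\'c, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999), 1--44.

\bibitem{marks}
A.~Marks, \emph{A determinacy approach to Borel combinatorics}, J. Amer. Math. Soc. \textbf{29} (2016), 579--600.

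\bibitem{martin75}
D.~A. Martin, \emph{Borel determinacy}, Ann. of Math. \textbf{102} (1975), 363--371.

\bibitem{simpson09}
S.~Simpson, \emph{Subsystems of second order arithmetic}, 2nd ed., Perspectives in Logic, Cambridge University Press, 2009.

\bibitem{towsner-westrick}
H.~Towsner and L.~Westrick, \emph{Borel combinatorics fail in HYP}, J. Math. Log. \textbf{23} (2023).

\bibitem{zermelo}
E.~Zermelo, \emph{Beweis, da{\ss} jede Menge wohlgeordnet werden kann}, Math. Ann. \textbf{59} (1904), 514--516.

\end{thebibliography}

\end{document}
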